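\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\MGL}{\mathbb{MGL}}
\newcommand{\PMGL}{\mathbb{PMGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\LL}{\mathcal L}
\newcommand{\et}{\mathrm{\acute et}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pro}{Pro}
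\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator*{\colim}{colim}

\title{\bf Coherent orientations\\ in stable $\mathbb A^1$-homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We refine the correspondence between orientations, ring maps out of the algebraic cobordism spectrum $\MGL$ and isomorphisms of formal group laws to highly structured ring spectra, over any base scheme. For $1\le n\le\infty$, an orientation of a periodic $E_n$-ring spectrum comes from an $E_n$-map exactly when its Euler class is $E_n$-multiplicative. With this we construct $E_\infty$ Adams operations on algebraic cobordism over $\Spec\Z$, and we determine all the isomorphisms of the universal formal group law which act on $\MGL$, or on a localization of it, by $E_\infty$-maps.
\end{abstract}

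\section{Introduction}

The question studied here comes from the construction of motivic Brown--Peterson spectra. Vezzosi derives it from the following theorem (\cite{Ve}, Thm.~4.3; see also \cite{PPR}, and \cite{NSO} for other bases). For an oriented ring spectrum $\mathbb E$ there are bijections between (i) the orientations of $\mathbb E$, (ii) the ring maps $\MGL\to\mathbb E$, and (iii) the formal group laws with a strict isomorphism to the given one. This is a statement about the homotopy category. But $\MGL$ is an $E_\infty$-ring spectrum, and one would like to know what becomes of (i) and (iii) when the maps in (ii) have to respect this structure.

We answer the question for (i) with an arbitrary target: the right replacement for an orientation is a coherently multiplicative top Chern class. For periodic ring spectra this holds at every level $E_n$, $1\le n\le\infty$ (Theorem \ref{euler}). We answer it for (iii) with the universal target $\MGL\otimes\Lambda$, $\Lambda\subset\Q$, which is the case used in \cite{Ve}. A strict isomorphism acts by an $E_\infty$-map if and only if, for each prime $p$ which is neither invertible in $\Lambda$ nor nilpotent on the base, it multiplies the universal Bernoulli numbers by the moments of a measure of mass one on $\Z_p^\times$ (Theorem \ref{main}). Most of the work goes into constructing these maps over $\Spec\Z$.

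In topology, structured orientations have been studied through power operations by Ando \cite{An}, through $p$-adic measures by Ando, Hopkins and Rezk \cite{AHR}, and through obstruction theory by Chadwick and Mandell \cite{CM} and by Hopkins and Lawson \cite{HL}. Carmeli and Luecke showed that the identity is the only ring endomorphism of $\MU$ which lifts to a map of cyclotomic bases \cite{CL2}. In the motivic setting, the Thom spectrum description of $\MGL$ by Bachmann and Hoyois \cite{BHoy} identifies $E_\infty$-orientations with trivializations of the $J$-homomorphism. Kaminski \cite{Ka} spells this out and constructs coherent Tate-valued Chern classes, following \cite{CL1}. The device of twisting Euler classes by a line bundle is taken from \cite{CL1}, and the use of Galois symmetry to obtain unstable Adams operations is Sullivan's \cite{Sul}. To include the residue characteristics we rely on the integral Hopkins--Morel theorem of Bachmann and Hopkins \cite{BHop}.

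The paper is organized as follows. Section 2 explains why Euler classes enter. Section 3 proves the theorem on Euler classes. In Section 4 we apply it to construct the Adams operations. Section 5 contains the classification by formal group laws, and Section 6 its consequences for the motivic Quillen idempotent.

Theorem \ref{main} decides which ring maps admit an $E_\infty$-structure. We do not compute the space of all such structures on a given map, and we do not obtain an explicit list of the $E_n$-maps for finite $n$.

\section{A motivation}

Nothing in this section is used later. The simplest changes of coordinate on a formal group law are the series $[a](x)/a$, and the corresponding ring maps are the Adams operations. On $p$-completed $\MU$ they are $E_\infty$-maps because the complex Adams conjecture holds at the level of spectra (see \cite{BHLS}, \S5). The motivic Adams conjecture of \cite{AERY} concerns one vector bundle at a time and provides no such coherence, so a different construction is needed.

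Consider the case $a=-1$. Duality $V\mapsto V^\vee$ commutes with direct sums, so the Euler class $e(V^\vee)$ is coherently multiplicative in $V$. To make a Thom class for $V$ out of it in the obvious way, one would have to identify the Thom spaces of $V$ and $V^\vee$, coherently with respect to direct sums. We shall see that this step can be omitted, because the Euler class alone produces an $E_\infty$-orientation. For general $a$ it then suffices to find a substitute for duality, that is, an unstable Adams operation on vector bundles. These operations are so rigid that they descend from $\C$ to $\Z[1/p]$ after \'etale realization.

\section{Oriented spectra and Euler classes}

Let $S$ be a quasi-compact quasi-separated scheme and $\SH(S)$ its stable $\infty$-category of motivic spectra. We write $x\in\MGL^{2,1}(\PP^\infty)$ for the canonical orientation, which is the Euler class of the universal line bundle on $\PP^\infty\simeq\BGL_1$. Its formal group law is the image of the universal law $F$ over the Lazard ring $L=\bigoplus_{k\ge0}L_k$. An orientation of an $E_\infty$-ring spectrum $\mathbb E$ is an \emph{$E_\infty$-orientation} if it is the image of $x$ under an $E_\infty$-map $\MGL\to\mathbb E$.

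A \emph{graded} spectrum is a $\Z$-indexed family of objects of $\SH(S)$, and graded spectra are multiplied by Day convolution. The stack $\mathrm{Vect}=(\BGL_n)_{n\ge0}$ of vector bundles is a graded commutative monoid under direct sum. There are maps of graded $E_\infty$-ring spectra
\[
\V=(\Sigma^\infty\BGL_{n+})_{n\ge0}\longrightarrow
\mathbb T=(\Sigma^\infty\mathrm{MGL}(n))_{n\ge0}\longrightarrow
\PMGL=(\Sigma^{2n,n}\MGL)_{n\in\Z}.
\]
The second is the map of Thom spectra induced by the map from $\mathrm{Vect}$ to the $K$-theory space (\cite{BHoy}, \S16). The first is induced by the zero sections, which form a symmetric monoidal natural transformation. Let $s\colon\V\to\PMGL$ be the composite. Let $\sigma\in\pi_{0,0}\V_1$ be the class of the trivial line bundle and $\beta\in\pi_{2,1}\V_1$ the reduced class of $\PP^1\subset\PP^\infty$. Then $u=s(\beta)$ is a unit, and the degree one part of $s$ is $xu$.

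\begin{definition}
Let $1\le n\le\infty$ and let $R$ be a graded $E_n$-ring spectrum. An \emph{$E_n$-Euler class} of $R$ is a graded $E_n$-map $e\colon\V\to R$ such that $e(\sigma)=0$ and $e(\beta)$ is a unit. Its \emph{underlying orientation} is $e_1\cdot e(\beta)^{-1}\in R_0^{2,1}(\PP^\infty)$. We denote by $\Eul_n(R)$ the union of components of the space of graded $E_n$-maps formed by these $e$.
\end{definition}

On a sum of $r$ line bundles, $e_r$ is the product of the classes $e_1$. Thus $e_r$ is a top Chern class, and the definition asks that the Whitney formula hold coherently. It does not mention Thom spaces.

\begin{lemma}\label{quotient}
There is a null-homotopy of $s(\sigma)$ which induces an equivalence of $\V$-modules $\V[\beta^{-1}]/\sigma\simeq\PMGL$.
\end{lemma}

\begin{proof}
The path from $0$ to $1$ in the trivial line bundle is a null-homotopy of the image of $\sigma$ in $\mathbb T_1$. It induces a $\V$-linear map $\V/\sigma\to\mathbb T$. Let $\xi_n$ be the universal bundle of rank $n\ge1$. In degree $n$ our map goes from the cofibre of $\BGL_{n-1}\to\BGL_n$ to $\xi_n/(\xi_n-0)$. It is induced by the zero section $\BGL_n\to\xi_n$ and by the map $\BGL_{n-1}\to\xi_n-0$, $V\mapsto(V\oplus\mathcal O,(0,1))$. Both are motivic equivalences, so $\V/\sigma\simeq\mathbb T$. The image of $\beta$ in $\mathbb T_1$ is the bottom cell of $\mathrm{MGL}(1)$, and multiplication by it gives the bonding maps of $\MGL$. Hence $\mathbb T[\beta^{-1}]\simeq\PMGL$.
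\end{proof}

Let $\W=\PMGL^{\PP^\infty_+}$ be the function spectrum, formed in each degree. It is a graded $E_\infty$-$\PMGL$-algebra, with an augmentation $\varepsilon\colon\W\to\PMGL$ given by the base point. Let $w\in\pi_{-2,-1}\W_0$ be the orientation of this copy of $\PP^\infty$. Tensoring with a line bundle preserves direct sums, so it defines a map of graded commutative monoids $\mathrm{Vect}\to\mathrm{Vect}^{\BGL_1}$. Composing with $s$ we get a graded $E_\infty$-map
\[
\tau\colon\V\longrightarrow\W,\qquad \varepsilon\tau\simeq s,\qquad \tau_1=(x+_Fw)\,u .
\]
In particular $\tau(\sigma)=wu$. Also $\tau(\beta)$ is a unit, being a power series in $w$ with constant term $u$.

\begin{proposition}\label{completion}
The map $\tau$ induces an equivalence $\V[\beta^{-1}]/\sigma\to\W/\sigma$.
\end{proposition}

\begin{proof}
The null-homotopy of Lemma \ref{quotient} gives maps $\V[\beta^{-1}]/\sigma\to\W/\sigma\to\PMGL$ whose composite is an equivalence. By the projective bundle theorem, $\W$ is the product of shifted copies of $\PMGL$ indexed by the powers of $w$. So the unit $\PMGL\to\W/\sigma$ is an equivalence. It is a section of the second map, which is therefore an equivalence too.
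\end{proof}

\begin{lemma}\label{modules}
Let $A\to B$ be a map of graded $E_\infty$-ring spectra and let $\sigma,\beta$ be homogeneous elements of $\pi_{**}A$ such that $A[\beta^{-1}]/\sigma\to B[\beta^{-1}]/\sigma$ is an equivalence. Let $R$ be a graded $E_n$-ring spectrum, $1\le n\le\infty$. Then $\Map_{E_n}(B,R)\to\Map_{E_n}(A,R)$ is an equivalence over the maps which send $\sigma$ to zero and $\beta$ to a unit.
\end{lemma}

\begin{proof}
By \cite{HA}, 4.8.5.11, 4.8.5.16 and 5.1.2.2, the space $\Map_{E_n}(A,R)$ is the space of $E_{n-1}$-monoidal colimit preserving functors $\Mod_A\to\Mod_R$ which are linear over graded spectra. Let $\mathcal N_A\subset\Mod_A$ be the localizing ideal generated by $A/\beta$ and $A[\sigma^{-1}]$. It consists of the modules $N$ with $N[\beta^{-1}]/\sigma=0$. The functor attached to a map $A\to R$ kills $\mathcal N_A$ exactly when $\beta$ becomes a unit and $\sigma$ becomes nilpotent. Such maps therefore form the space of $E_{n-1}$-monoidal linear colimit preserving functors $\Mod_A/\mathcal N_A\to\Mod_R$. The same holds for $B$. By hypothesis $A\to B$ is an equivalence in $\Mod_A/\mathcal N_A$, so that $\Mod_A/\mathcal N_A\simeq\Mod_B/\mathcal N_B$. It remains to restrict to the components where $\sigma$ maps to zero.
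\end{proof}

\begin{theorem}\label{euler}
Let $1\le n\le\infty$ and let $R$ be a graded $E_n$-ring spectrum over $S$.

{\rm(i)} Composition with $\tau$ is an equivalence from the space of graded $E_n$-maps $\W\to R$ which send $w$ to zero onto $\Eul_n(R)$.

{\rm(ii)} The map $s^*\colon\Map_{E_n}(\PMGL,R)\to\Eul_n(R)$ has a retraction $e\mapsto\varphi_e$, natural in $R$, such that $\varphi_e(x)$ is the underlying orientation of $e$.

In particular, an orientation is induced by a graded $E_n$-map $\PMGL\to R$ if and only if it underlies an $E_n$-Euler class.
\end{theorem}

\begin{proof}
Part (i) follows from Proposition \ref{completion} and Lemma \ref{modules}. For an Euler class $e$, let $\tilde e\colon\W\to R$ be its extension and let $\varphi_e$ be the restriction of $\tilde e$ to $\PMGL$. If $e=\varphi s=\varphi\varepsilon\tau$, then $\tilde e=\varphi\varepsilon$ and $\varphi_e=\varphi$, so we have a retraction. Since $\tau_1$ differs from $xu$ by a multiple of $w$, we have $e_1=\tilde e(\tau_1)=\varphi_e(x)\varphi_e(u)$. Restricting to $\PP^1$ gives $e(\beta)=\varphi_e(u)$.
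\end{proof}

\begin{remark}\label{ungraded}
For $n=\infty$ the grading costs nothing: an $E_\infty$-map $\MGL\to\mathbb E$ is the degree zero part of $\PMGL\to\mathbb E\wedge_{\MGL}\PMGL$. So an orientation of any $E_\infty$-ring spectrum $\mathbb E$ is an $E_\infty$-orientation if and only if it underlies an $E_\infty$-Euler class of some $R$ with $R_0=\mathbb E$. The arguments of this section apply unchanged to $\MU$.
\end{remark}

\section{Adams operations}

In this section $p$ is a prime and $a$ is an integer prime to $p$. We begin in topology.

We use the filtration by rank, as in \cite{AL} and \cite{HL}. For $n\ge2$, let $\mathcal C_n$ be the category of families $I=(n_i)_{i\in I}$ of at least two positive integers with sum $n$. A morphism $I\to J$ is a map of index sets such that each $n_j$ is the sum of the $n_i$ in its fibre. Let $A,B$ be $\mathbb N$-graded commutative monoids with $A_0=B_0=*$ in an $\infty$-category with finite products, and put $A_I=\prod_iA_{n_i}$. The space of maps $A\to B$ is the limit of the spaces $T_n$ of maps defined in ranks at most $n$, where $T_1=\Map(A_1,B_1)$ and
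\begin{equation}\label{tower}
T_n=T_{n-1}\times_{\lim_{I\in\mathcal C_n^{\rm op}}\Map(A_I,B_n)}\Map(A_n,B_n).
\end{equation}
Indeed, after embedding in presheaves, an extension of a monoid from ranks $<n$ to rank $n$ is an object under the rank $n$ part of its operadic left Kan extension, and this part is $\colim_{\mathcal C_n}A_I$.

We also need two facts about a compact connected Lie group $G$.

(a) A map $BG\to BG^\wedge_p$ which is homotopic to the canonical map on the classifying space of a maximal torus is homotopic to the canonical map. The component of this map in $\Map(BG,BG^\wedge_p)$ is $BZ(G)^\wedge_p$, where $Z(G)$ is the centre (\cite{JMO}, \cite{DW}).

(b) For a torus $Z\subset G$, the component of the inclusion in $\Map(BZ,BG^\wedge_p)$ is $BC_G(Z)^\wedge_p$, where $C_G(Z)$ is the centralizer (\cite{No}).

\begin{proposition}\label{rigid}
The space of endomorphisms of the graded commutative monoid $(BU(n)^\wedge_p)_{n\ge0}$ which extend the identity of $BU(1)^\wedge_p$ is contractible.
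\end{proposition}

\begin{proof}
Put $U(I)=\prod_iU(n_i)$. By (\ref{tower}) it suffices to show that the fibre of
\begin{equation}\label{restr}
\Map(BU(n),BU(n)^\wedge_p)\longrightarrow\lim_{I\in\mathcal C_n^{\rm op}}\Map(BU(I),BU(n)^\wedge_p)
\end{equation}
through the canonical map is contractible. Applying (a) with $I=(1,\dots,1)$, we may replace every mapping space by the component of the canonical map.

The centre $Z=U(1)^I$ of $U(I)$ has centralizer $U(I)$ in $U(n)$. By (b), the map $\Map(BZ,BU(I)^\wedge_p)\to\Map(BZ,BU(n)^\wedge_p)$ is an equivalence on the components of the inclusions. Taking sections over $B(U(I)/Z)$, we get the same statement with $BU(I)$ in place of $BZ$. By (a), our component of $\Map(BU(I),BU(n)^\wedge_p)$ is then $K(\Z_p^I,2)$. So (\ref{restr}) becomes the diagonal
\[
K(\Z_p,2)\longrightarrow\lim_IK(\Z_p^I,2)=\Map(|\mathcal E|,K(\Z_p,2)),
\]
where $\mathcal E$ is the category of pairs $(I,i)$ with $I\in\mathcal C_n$ and $i\in I$.

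It remains to see that $|\mathcal E|$ is contractible. Let $\mathcal E'$ be the full subcategory where $n_i=1$. Its inclusion has a right adjoint, which splits a marked entry $n_i>1$ into a marked entry $1$ and an unmarked entry $n_i-1$. And $\mathcal E'$ has the terminal object $(1,n-1)$.
\end{proof}

Now let $S_0=\Spec\Z[1/p]$, and let $\mathcal D$ be the $\infty$-category of $p$-complete hypersheaves of spectra on the small \'etale site of $S_0$. By Bachmann's rigidity theorem \cite{Ba}, $\mathcal D$ is equivalent to the $p$-completed \'etale localization of $\SH(S_0)$. This gives a symmetric monoidal left adjoint
\[
\Rea\colon\SH(S_0)\longrightarrow\mathcal D,
\]
whose stalk at $\Spec\C$ is $p$-completed Betti realization. For a motivic spectrum $\mathbb E$ we write $\mathbb E^{\et}$ for the image of $\Rea\mathbb E$ under the right adjoint. Postnikov towers converge in $\mathcal D$, since $S_0$ has locally finite $p$-cohomological dimension.

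\begin{proposition}\label{unstable}
The graded $E_\infty$-ring $\Rea\V$ has an endomorphism whose degree one part is induced by the $a$-th tensor power of line bundles.
\end{proposition}

\begin{proof}
\emph{Step 1: completions.} A space is $p$-finite if it has finitely many components and finitely many nonzero homotopy groups, all of them finite $p$-groups. Such spaces are built from the $K(\Fp,i)$ by finite limits and finite disjoint unions. Let $U$ range over the pointed connected finite \'etale covers of $S_0$. We have $\colim_UH^i_{\et}(U,\Fp)=0$ for $i>0$ (\cite{Mi}, II.2.9). Hence $\colim_UY(U)\simeq Y$ for every constant $p$-finite sheaf $Y$.

Let $\LL$ be the $\infty$-category of \'etale sheaves of spaces on $S_0$ which become constant and $p$-finite on some $U$. By what precedes, every finite diagram in $\LL$ becomes constant on some $U$. So $\LL$ is closed under finite limits and internal mapping objects, and the stalk of $Y\in\LL$ at $\Spec\C$ is $Y_\C=\colim_UY(U)$.

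The functor $\omega\colon\Pro(\LL)\to\mathrm{Spaces}$, $\{W_\alpha\}\mapsto\lim_\alpha W_{\alpha,\C}$, preserves limits. It is also conservative. Indeed, a map $W\to W'$ inverted by $\omega$ induces an equivalence of profinite spaces $W_\C\to W'_\C$ (\cite{SAG}, E.3.1.6). For $Y\in\LL$, the map $\colim Y^{W'_\alpha}\to\colim Y^{W_\alpha}$ of filtered colimits of locally constant sheaves is then an equivalence on one stalk, hence on all. These sheaves are uniformly truncated, so global sections commute with the colimits, and $\Map(W',Y)\simeq\Map(W,Y)$.

Each $Y\in\LL$ defines a motivic space by pullback to smooth $S_0$-schemes. Let $X$ be a finite product of spaces $\BGL_n$. The sheaf $Y^X=Y(X\times-)$ lies in $\LL$ and has stalk $\Map(X(\C),Y_\C)$. To see this, reduce to $Y=K(\Fp,i)$, where it is the computation of the \'etale cohomology of Grassmannians. Let $\widehat X\in\Pro(\LL)$ represent the left exact functor $Y\mapsto Y(X)$. For a $p$-finite space $Y$, Weil restriction along the covers $U$ gives
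\[
\Map(\widehat X_\C,Y)=\colim_UY(X\times U)=\Map(X(\C),Y).
\]
So $\widehat X_\C$ is the $p$-profinite completion of $X(\C)$, and $\omega\widehat X=X(\C)^\wedge_p$. As $\omega$ is conservative, $X\mapsto\widehat X$ preserves finite products. Finally, for $W\in\Pro(\LL)$ the object $\lim_\alpha W_\alpha^X$ is an internal mapping object from $\widehat X$ to $W$, and $\omega$ carries it to $\Map(X(\C),\omega W)$.

\emph{Step 2: descent.} By Step 1, $M=(\widehat{\BGL}_n)_n$ is a graded commutative monoid in $\Pro(\LL)$, and $\omega M$ is the monoid of Proposition \ref{rigid}. Form the tower (\ref{tower}) with internal mapping objects. This shows that the endomorphisms of $M$ which extend the $a$-th power map of $M_1$ are represented by an object $T\in\Pro(\LL)$. It also shows that $\omega T$ is the space of endomorphisms of $\omega M$ which extend the degree $a$ map of $K(\Z_p,2)$.

The group $\pi_1(S_0)$ acts on the monoid $\omega M$. On $\pi_2(\omega M_1)=\Z_p(1)$ it acts by the cyclotomic character, which is onto $\Z_p^\times$. So $\omega M$ has an automorphism of degree $a$ in rank one. Composition with it identifies $\omega T$ with the contractible space of Proposition \ref{rigid}. Hence $T$ is a terminal object, and we get an endomorphism $\psi$ of $M$ extending the $a$-th power map.

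\emph{Step 3: stabilization.} The functor $\widehat\Sigma\colon\Pro(\LL)\to\mathcal D$, $\{W_\alpha\}\mapsto\lim_\alpha\Rea\Sigma^\infty W_{\alpha+}$, is lax symmetric monoidal. The maps $X\to\widehat X$ give a monoidal transformation $\Rea\Sigma^\infty X_+\to\widehat\Sigma\widehat X$. We claim that it is an equivalence.

Write $\widehat X=\{W_\alpha\}$ and consider
\[
\Rea\Sigma^\infty X_+/p\longrightarrow\{\Sigma^\infty W_{\alpha+}/p\}.
\]
All these objects are connective, with finite locally constant homotopy sheaves. For the source this holds because $X$ has finitely many cells $S^{2i,i}$ for each $i$. On the stalk at $\Spec\C$ the map is a pro-isomorphism in mod $p$ homology by Step 1, hence a pro-isomorphism on each homotopy group. It is therefore a pro-isomorphism on each homotopy sheaf, and an equivalence of pro-objects after each Postnikov truncation. Passing to the limit proves the claim. Thus $\Rea\V\simeq\widehat\Sigma M$, and $\widehat\Sigma\psi$ is the required endomorphism.
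\end{proof}

We have to return from the \'etale theory over $\Z[1/p]$ to algebraic cobordism over $\Z$. Let $j\colon S_0\to\Spec\Z$ be the inclusion.

\begin{lemma}\label{coefficients}
Let $R=\MGL^\wedge_p$ in $\SH(\Z)$ and let $R'=j_*\MGL^{\et}$.

{\rm(i)} We have $\pi_{2n,n}R=L_n\otimes\Z_p$, and all the groups $\pi_{*,*}(R/p)$ are finite.

{\rm(ii)} The map $\pi_{2n+i,n}R\to\pi_{2n+i,n}R'$ is bijective for $i=0$ and $i\ge2$, and injective for $i=1$.

{\rm(iii)} Over $\Fp$ we have $\pi_{2n+i,n}\MGL^\wedge_p=0$ for $i\ne0$.
\end{lemma}

\begin{proof}
By \cite{BHop}, Thms.~7.2 and 7.3, the quotient of $\MGL$ by the generators of $L$ is $H\Z$, and the slices of $\MGL$ are $\Sigma^{2m,m}H\Z\otimes L_m$. The $m$-th effective cover is then built from cells $S^{2k,k}$ with $k\ge m$ (\cite{Sp}). So the slice filtration is finite on each homotopy group, by stable connectivity (\cite{Dr}). The spectrum of maps from $S^{2n,n}$ to $\MGL^\wedge_p$ therefore has a complete filtration with quotients
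\begin{equation}\label{slices}
L_{n+b}\otimes R\Gamma_{\rm mot}(-,\Z_p(b))[2b],\qquad b\in\Z .
\end{equation}
\'Etale realization turns the slice tower into a Postnikov tower. So there is a compatible complete filtration for $\MGL^{\et}$, with \'etale in place of motivic cohomology.

Over $\Fp$, motivic cohomology with coefficients in $\Z_p$ is $\Z_p$ in bidegree $(0,0)$ and zero elsewhere (\cite{GL}). This gives (iii). Over $S_0$, with coefficients in $\Z/p^r$ or $\Z_p$, the motivic group $H^{c,b}$ equals the \'etale group for $c\le b$ (\cite{Ge}). It vanishes for $c>b$; in the case $c=b+1$ this is the vanishing of $\mathrm{Pic}$ and $SK_1$ of $\Z[1/p]$ and of the higher Milnor $K$-groups of finite fields. By the localization sequence, the cofibre of restriction from $\Z$ to $S_0$ on (\ref{slices}) is zero for $b\ne1$, and is concentrated in homotopical degree $1$ for $b=1$.

It follows that, over $\Z$ and over $S_0$, only $b=0$ contributes to $\pi_{2n,n}$. Its contribution $L_n\otimes\Z_p$ survives, since it comes from the Lazard ring. The mod $p$ \'etale cohomology groups of $S_0$ are finite, so (i) follows. We also see that restriction from $\Z$ to $S_0$ has the property stated in (ii).

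It remains to show that the fibre $\Theta(S_0)$ of the map from the motivic to the \'etale mapping spectrum over $S_0$ has $\pi_i=0$ for $i\ge-1$. In this range, the homotopy groups of its filtration quotients are sums of groups $H^c_{\et}(S_0,\Z_p(b))$ with $b<c\le2b$. If $c=2$, then $b=1$, and the group is zero because $\mathrm{Pic}(S_0)=0$ and $\mathrm{Br}(S_0)$ is finite. If $c\ge3$, the group maps isomorphically to $H^c_{\et}(\mathbb R,\Z_p(b))$ (\cite{Mi}, I.4.10). This settles the case of odd $p$.

Let $p=2$. The same description holds over $\mathbb R$, and $H^2_{\et}(\mathbb R,\Z_2(1))=0$. So the fibre of $\Theta(S_0)\to\Theta(\mathbb R)$ has $\pi_i=0$ for $i\ge-1$, and it suffices to treat $\Theta(\mathbb R)$. Equivariant Betti realization takes the slice tower of $\MGL$ to that of Real cobordism $\MU_{\mathbb R}$ (\cite{He}). It identifies (\ref{slices}) with the corresponding Bredon cohomology of a point when $b\ge0$ (\cite{HO}). When $b<0$ the motivic term is zero. The Bredon term then has $\pi_i=L_{n+b}\otimes\widetilde H^{\,b-i}_{C_2}(S^{|b|\,\mathrm{sgn}};\Z_2)$, which is zero for $i\ge-1$. Finally, $\MU_{\mathbb R}$ is $2$-adically Borel complete (\cite{HK}, Thm.~4.1), so its equivariant homotopy groups are those of the \'etale theory over $\mathbb R$. Hence $\pi_i\Theta(\mathbb R)=0$ for $i\ge-1$.
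\end{proof}

\begin{lemma}\label{lift}
Let $R\to R'$ be a map of $E_\infty$-$\MGL$-algebras which on $\pi_{2*+i,*}$ is bijective for $i=0$ and $i\ge2$, and injective for $i=1$. Then every $E_\infty$-map $\varphi'\colon\MGL\to R'$ lifts to an $E_\infty$-map $\MGL\to R$.
\end{lemma}

\begin{proof}
Put $A=\pi_{2*,*}R$ and $H=\pi_{2*,*}(R\wedge\MGL)$. Then $H$ is a polynomial algebra over $A$. Let $N$ be the cokernel of the map on $\pi_{2*+1,*}$, regarded as an $H$-module through $\varphi'_*\colon H\to A$. Since $R\wedge\MGL$ is a sum of modules $\Sigma^{2k,k}R$, we have
\[
\pi_i\Map(\MGL^{\wedge r},R)=\Hom_A(H^{\otimes r},\pi_{2*+i,*}R),
\]
and similarly for $R'$. Hence the lifts to $R$ of the composite $\MGL^{\wedge r}\to\MGL\to R'$ form a \emph{discrete} space $D(r)$, which is a torsor under $\Hom_A(H^{\otimes r},N)$.

The sets $D(r)$ form a lax symmetric monoidal contravariant functor on finite sets. The $E_\infty$-lifts of $\varphi'$ are the monoidal transformations from the terminal functor to $D$. As $D$ takes values in sets, these are just the elements $\varphi\in D(1)$ with $m^*\varphi=\varphi\cdot\varphi$ and $\eta^*\varphi=1$, where $m$ and $\eta$ are the product and the unit of $\MGL$.

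Choose any $\varphi\in D(1)$ and put $c=m^*\varphi-\varphi\cdot\varphi\in\Hom_A(H\otimes H,N)$. By associativity and commutativity, $c$ is a symmetric Hochschild $2$-cocycle. Changing $\varphi$ changes $c$ by an arbitrary coboundary. The commutative square-zero extension of $H$ defined by $c$ splits, because $H$ is polynomial. So we can arrange that $c=0$. Then $\eta^*\varphi-1=-c(1\otimes1)=0$ as well.
\end{proof}

\begin{theorem}\label{adams}
The class $[a]_F(x)/a$ is an $E_\infty$-orientation of $\MGL^\wedge_p$ in $\SH(\Z)$.
\end{theorem}

\begin{proof}
Compose the endomorphism of Proposition \ref{unstable} with $\Rea s$. By adjunction we get a graded $E_\infty$-map $e\colon\V\to\PMGL^{\et}$ over $S_0$ with $e_1=[a]_F(x)u$. Thus $e(\sigma)=0$ and $e(\beta)=au$, so $e$ is an Euler class. Theorem \ref{euler} gives an $E_\infty$-map $\MGL\to\MGL^{\et}$ which takes $x$ to $[a]_F(x)/a$. Its adjoint $\MGL\to j_*\MGL^{\et}$ lifts to $\MGL^\wedge_p$ by Lemmas \ref{coefficients} and \ref{lift}.
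\end{proof}

\section{Orientations, $E_\infty$-maps and formal group laws}

A \emph{coordinate} over a torsion free ring $\Lambda$ is a series $f(x)=x+\sum_{k\ge1}a_kx^{k+1}$ with $a_k\in L_k\otimes\Lambda$. Equivalently, it is a homogeneous strict isomorphism from $F$ to another formal group law. Define $B_k(f)\in L_k\otimes\Lambda\otimes\Q$ by
\[
\log\frac{f(\exp_Fz)}{z}=\sum_{k\ge1}B_k(f)\frac{z^k}{k!},
\]
and write $B_k$ for $B_k(x)$. Up to sign, the $B_k$ are the universal form of the divided Bernoulli numbers used in \cite{AHR}. We have $L\otimes\Q=\Q[B_1,B_2,\dots]$, and the $B_k(f)$ determine $f$.

By a \emph{measure} we mean a $\Z_p$-valued measure. For a measure $\mu$ on $\Z_p^\times$, let $f_\mu$ be the coordinate over $\Q_p$ with
\[
B_k(f_\mu)=B_k\int_{\Z_p^\times}a^k\,d\mu(a)\qquad(k\ge1).
\]
The Dirac measure $\delta_a$ gives $[a]_F(x)/a$.

\begin{proposition}\label{existence}
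If $\mu$ has total mass one, then $f_\mu$ is a coordinate over $\Z_p$, and $f_\mu(x)$ is an $E_\infty$-orientation of $R=\MGL^\wedge_p$ in $\SH(\Z)$.
\end{proposition}

\begin{proof}
The Thom isomorphism $R\wedge\MGL\simeq R\wedge\Sigma^\infty\BGL_+$ is an equivalence of $E_\infty$-$R$-algebras (\cite{BHoy}, \S16). So $x\,v(x)$ is an $E_\infty$-orientation exactly when $v(x)$ is the restriction to $\PP^\infty$ of an $E_\infty$-map $\BGL\to\mathrm{GL}_1R$. Such series $v$ form a group under multiplication. Suppose first that $\mu=\sum n_i\delta_{a_i}$ is a finite sum, with $a_i,n_i\in\Z$ and $\sum n_i=1$. Then
\[
f_\mu(x)=x\prod_i\Bigl(\frac{[a_i]_F(x)}{a_ix}\Bigr)^{n_i},
\]
and the assertion follows from Theorem \ref{adams}.

A general $\mu$ is the weak limit of a sequence of such measures $\mu_m$. The coefficients of $f_{\mu_m}$ converge to those of $f_\mu$, which are therefore integral. Choose a non-principal ultrafilter on $\mathbb N$, and let $R'$ be the $p$-completion of $\colim_J\prod_{m\in J}R$, where $J$ runs over the ultrafilter. The homotopy groups of $R'/p$ are the ultrapowers of those of $R/p$, which are finite by Lemma \ref{coefficients}. So the diagonal $R\to R'$ is an isomorphism on $\pi_{**}$. Under this isomorphism a convergent sequence in $L_k\otimes\Z_p$ corresponds to its limit. Hence the $E_\infty$-maps realizing the $f_{\mu_m}$ assemble to an $E_\infty$-map $\MGL\to R'$ which takes $x$ to $f_\mu(x)$. It lifts to $R$ by Lemma \ref{lift}.
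\end{proof}

For the converse we use Ando's relation (\cite{An}; compare \cite{CL2}, \S2), in the following form. If $v$ is a series over $L\otimes\Z_p$ and $\Phi$ is a formal group law over a $\Z_p$-algebra, we write $v_\Phi$ for the specialization of $v$.

\begin{lemma}\label{ando}
Suppose that an $E_\infty$-map $\MU\to\MU^\wedge_p$ takes $x$ to $x\,v(x)$. Let $\Phi$ be a formal group law over a local ring $O$ which is finite and free over $\Z_p$. Let $h$ be a non-zero-divisor in the maximal ideal with $[p]_\Phi(h)=0$, and let $H$ be the group it generates. Then $g(x)=\prod_{h'\in H}(x+_\Phi h')$ is a homomorphism from $\Phi$ to a formal group law $\Psi$ over $O$, and
\[
v_\Psi(g(x))=\prod_{h'\in H}\frac{v_\Phi(x+_\Phi h')}{v_\Phi(h')} .
\]
\end{lemma}

\begin{proof}
Let $P$ be the total $C_p$-power operation of \cite{Q} on even degree $\MU^\wedge_p$-cohomology. Modulo transfers it is a ring homomorphism. On coefficients it takes values in $(L\otimes\Z_p)[[t]]/([p]_F(t)/t)$, and $P(x)=\prod_{i=0}^{p-1}(x+_F[i]_F(t))$. Applying $P$ to the Euler class of a tensor product of line bundles shows that $P(x)$ is a homomorphism $F\to P_*F$.

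By the Thom isomorphism, $v$ extends to an infinite loop map $BU\to\mathrm{GL}_1\MU^\wedge_p$. So $P(v(\xi))=v(\xi\otimes\C[C_p])$ for every virtual bundle $\xi$ of rank zero. For the reduced universal line bundle this reads
\[
(P_*v)(P(x))=\prod_{i=0}^{p-1}\frac{v(x+_F[i]_F(t))}{v([i]_F(t))}.
\]
Now specialize $F$ to $\Phi$ and $t$ to $h$.
\end{proof}

\begin{proposition}\label{necessity}
If an $E_\infty$-map $\MU\to\MU^\wedge_p$ takes $x$ to $f(x)$, then $f=f_\mu$ for a measure $\mu$ of mass one on $\Z_p^\times$.
\end{proposition}

\begin{proof}
Write $f=xv$ and $Q_k=B_k(f)-B_k$. This is a polynomial over $\Q_p$ in $B_1,\dots,B_k$, homogeneous of weight $k$. Let $y\colon\Phi\to\Psi$ be a homomorphism over a ring $O$ as above, with $y'(0)$ invertible in $O\otimes\Q$. Put $z=\log_\Phi x$, and define $b(y)=(b_1(y),b_2(y),\dots)$ by $\log\bigl(y/(y'(0)z)\bigr)=\sum b_k(y)z^k/k!$. Since $y=\exp_\Psi(y'(0)z)$, homogeneity gives
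\begin{equation}\label{logv}
\log v_\Psi(y(x))=\sum_{k\ge1}Q_k(b(y))\frac{z^k}{k!}.
\end{equation}

\emph{Height two.} Let $\Phi$ have height two over the ring of integers $O$ of a finite extension $K$ of $\Q_p$. Take $K$ so large that the group $\Gamma$ of $p$-torsion points in $O$ is $(\Z/p)^2$. For $y\in x\,O[[x]]^\times$ and a subgroup $H\subset\Gamma$, put $y_H(x)=\prod_{h\in H}y(x+_\Phi h)$. Apply Lemma \ref{ando} to the transform of $\Phi$ by $y$, twice in succession if $H=\Gamma$. We find that $y_H$ is a homomorphism $\Phi\to\Psi_H$, and that $v_H=v_{\Psi_H}\circ y_H$ is a constant multiple of $\prod_{h\in H}v_0(x+_\Phi h)$. Each nonzero point of $\Gamma$ lies in exactly one of the $p+1$ subgroups of order $p$. Therefore $\prod_{|H|=p}v_H=v_0^p\,v_\Gamma$.

Fix $k$ and keep only the first $k$ entries of each sequence. For $h\ne0$, let $\gamma_h\in K^k$ consist of the coefficients of $z^i/i!$ in $\log(y(x+_\Phi h)/y(h))$. Put $b=b(y)$ and $d_H=\sum_{0\ne h\in H}\gamma_h$, so that $b(y_H)=b+d_H$. By (\ref{logv}),
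\begin{equation}\label{hecke}
\sum_{|H|=p}Q_k(b+d_H)=p\,Q_k(b)+Q_k\Bigl(b+\sum_{|H|=p}d_H\Bigr).
\end{equation}
By polynomial interpolation, the $k$-jets of $y/x$ at the points of $\Gamma$ can be prescribed independently, provided they are close to the jets of the constant $1$. So the vectors $b$ and $d_H$ fill a nonempty open subset of $(K^k)^{p+2}$ as $y$ varies, and (\ref{hecke}) is an identity of polynomials. Setting $b$ and all but two of the $d_H$ equal to zero shows that $Q_k$ is additive, hence linear. As it has weight $k$, we get $Q_k=\nu_kB_k$ with $\nu_k\in\Q_p$.

\emph{Height one.} Let $\Phi$ be the multiplicative law over $O=\Z_p[\mu_p][\epsilon]/(\epsilon^2)$, with $q=1+x=e^z$, and let $y=x(1+\epsilon x)$. Then $b_k(y)=c_k+\epsilon$, where for $k\ge2$ the number $kc_k$ is the $k$-th Bernoulli number. By (\ref{logv}),
\[
v_0=C\cdot(1+\epsilon A),\qquad C=\exp\sum_{k\ge1}\nu_kc_k\frac{z^k}{k!},\qquad A=\sum_{k\ge1}\nu_k\frac{z^k}{k!}.
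\]
Thus $C$ and $A$ lie in $\Z_p[[x]]$. By Mahler's theorem, $A=\int q^a\,d\nu(a)$ for a measure $\nu$ on $\Z_p$, whose $k$-th moment is $\nu_k$.

For $H=\mu_p$ we have $y_H=\pm(q^p-1)(1-p\epsilon)$. So $b(y_H)$ does not involve $\epsilon$, and neither does $v_H$. The $\epsilon$-linear part of Lemma \ref{ando} now says that
\[
\sum_{\zeta^p=1}A(\zeta q-1)=p\int_{p\Z_p}q^a\,d\nu(a)
\]
is constant. Hence the restriction of $\nu$ to $p\Z_p$ is a multiple of $\delta_0$. If $\nu'$ is its restriction to $\Z_p^\times$, then $\nu_k=\int a^k\,d\nu'$ for all $k\ge1$.

Finally, $d/dz=(1+x)\,d/dx$ preserves $\Z_p[[x]]$. Differentiating $\log C$ therefore gives $\nu_kc_k\in\Z_p$. For $k=(p-1)p^m$ with $m\ge1$, the number $c_k$ has valuation $-m-1$ by the von Staudt--Clausen theorem. So these $\nu_k$ tend to zero as $m$ grows. They also tend to the total mass of $\nu'$. Thus $\mu=\delta_1+\nu'$ has mass one, and $f=f_\mu$.
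\end{proof}

Let $\Lambda$ be a subring of $\Q$ and put $\MGL_\Lambda=\MGL\otimes\Lambda$. By the theorem of Vezzosi recalled in the Introduction, a coordinate $f$ over $\Lambda$ determines a map of ring spectra $\varphi_f\colon\MGL\to\MGL_\Lambda$ with $\varphi_f(x)=f(x)$. It takes $B_k$ to $B_k(f)$. Over a field, every ring map $\MGL\to\MGL_\Lambda$ has this form, since there $\pi_{2*,*}\MGL=L$ (\cite{BHop}, Thm.~7.6).

\begin{theorem}\label{main}
Let $S$ be a quasi-compact quasi-separated scheme, $\Lambda$ a subring of $\Q$ and $f$ a coordinate over $\Lambda$. The following are equivalent:

{\rm(i)} the orientation $f(x)$ of $\MGL_\Lambda$ underlies an $E_\infty$-Euler class;

{\rm(ii)} the map of ring spectra $\varphi_f\colon\MGL\to\MGL_\Lambda$ lifts to an $E_\infty$-map in $\SH(S)$;

{\rm(iii)} for every prime $p$ which is neither invertible in $\Lambda$ nor nilpotent on $S$, there is a measure $\mu$ of mass one on $\Z_p^\times$ such that
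\[
B_k(f)=B_k\int_{\Z_p^\times}a^k\,d\mu(a)\qquad\text{for all }k\ge1 .
\]
\end{theorem}

\begin{proof}
The equivalence of (i) and (ii) is Remark \ref{ungraded}.

Assume (ii), and let $p$ be as in (iii). Pull back to a geometric point of $S$ of characteristic different from $p$, and apply $p$-complete \'etale realization. The stalks of $\Rea$ at the geometric points of $\Spec\Z[1/p]$ are related by symmetric monoidal specialization maps. These are equivalences on invertible objects, hence on cellular ones. So we may compute at the complex point, and we obtain an $E_\infty$-map $\MU\to\MU^\wedge_p$ taking $x$ to $f(x)$. Proposition \ref{necessity} gives (iii).

Assume (iii), and let $p$ be a prime which is not invertible in $\Lambda$. We claim that $f(x)$ is an $E_\infty$-orientation of $\MGL^\wedge_p$ over $S$. If $p$ is not nilpotent on $S$, this follows from Proposition \ref{existence} by base change. Otherwise $S_{\rm red}$ is an $\Fp$-scheme and $\SH(S)\simeq\SH(S_{\rm red})$, so it suffices to work over $\Fp$. There the spaces $\Map(\MGL^{\wedge r},\MGL^\wedge_p)$ are discrete by Lemma \ref{coefficients}(iii), and every map of ring spectra is an $E_\infty$-map. This proves the claim.

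It remains to glue. Put $R=\MGL_\Lambda$ and $\widehat R=\prod_p\MGL^\wedge_p$, the product over the primes not invertible in $\Lambda$. For an $E_\infty$-$\MGL$-algebra $A$, let $\mathrm{Or}(A)$ be the space of unital maps $\Sigma^{-2,-1}\Sigma^\infty\PP^\infty\to A$. If $A$ is rational, then $\Map_{E_\infty}(\MGL,A)\to\mathrm{Or}(A)$ is an equivalence. Indeed, $A\wedge\MGL$ is then the free $E_\infty$-$A$-algebra on $\bigoplus_{i\ge1}\Sigma^{2i,i}A$, because permutations act on the smash powers of $\Sigma^{2i,i}A$ over $A$ by maps homotopic to the identity. Both functors of $A$ preserve the pullback $R=\widehat R\times_{\widehat R_\Q}R_\Q$. It follows that
\[
\Map_{E_\infty}(\MGL,R)\simeq\Map_{E_\infty}(\MGL,\widehat R)\times_{\mathrm{Or}(\widehat R)}\mathrm{Or}(R).
\]
By the claim, the right-hand side has a point over $f(x)\in\mathrm{Or}(R)$. This proves (ii).
\end{proof}

\begin{remark}
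The maps in question are plentiful, even for $\Lambda=\Z$ and $S=\Spec\Z$. The polynomials $h\in\Q[t]$ with $h(\Z_p^\times)\subset\Z_p$ for all $p$ form a free abelian group of infinite rank, with $1$ as a basis element. Let $\lambda$ be any homomorphism from this group to $\Z$ with $\lambda(1)=1$. It defines a measure of mass one at every prime. By Proposition \ref{existence}, the series $f$ with $B_k(f)=\lambda(t^k)B_k$ is a coordinate over $\Z$, and it satisfies (iii). So there are uncountably many $E_\infty$-operations. Each of them acts on the $E_\infty$-orientations of every motivic $E_\infty$-ring spectrum. Sequences of the same kind describe the infinite \emph{sums} of Adams operations in $\MU$ studied by G\'alvez and Whitehouse \cite{GW}.
\end{remark}

\section{The motivic Quillen idempotent and its $E_\infty$ substitutes}

We apply Theorem \ref{main} to idempotents and automorphisms. For simplicity the base is now a field, as in \cite{Ve}. Ring maps and $E_\infty$-maps $\MGL\to\MGL_\Lambda$ extend uniquely over $\MGL_\Lambda$.

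\begin{corollary}
{\rm(i)} In characteristic $p$, the motivic Quillen idempotent on $\MGL_{(p)}$ is an $E_\infty$-map, and $\mathbb{BP}$ is an $E_\infty$-$\MGL$-algebra.

{\rm(ii)} In any other characteristic, exactly $2^{p-2}$ idempotent ring endomorphisms of $\MGL_{(p)}$ lift to $E_\infty$-maps. They are indexed by the subsets $J\subset\Z/(p-1)$ which contain $0$. The idempotent ${\rm e}_J$ fixes $B_k$ if the class of $k$ lies in $J$, and kills it otherwise. Its image is an $E_\infty$-$\MGL$-algebra, and none of these images is $\mathbb{BP}$.
\end{corollary}

\begin{proof}
The telescope of an $E_\infty$-endomorphism of $\MGL_{(p)}$ is an $E_\infty$-$\MGL$-algebra. In case (i), condition (iii) of Theorem \ref{main} is empty.

In case (ii), composition of operations corresponds to convolution of measures. So we have to find the idempotents of mass one in $\Z_p[[\Z_p^\times]]$. This ring is a product of $p-1$ local rings indexed by $\Z/(p-1)$, and the $k$-th moment factors through the factor indexed by $k$. This gives the stated list. All these measures have rational moments, so the $f_\mu$ are coordinates over $\Z_{(p)}$. The rational coefficient ring of the image of ${\rm e}_J$ has a polynomial generator of weight $2(p-1)$, while that of $\mathbb{BP}$ has generators only in the weights $p^i-1$.
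\end{proof}

The fact that the Quillen idempotent is not $E_\infty$ in case (ii) also follows from known results in topology; see \cite{Suk} and the references there. The smallest idempotent of the list, for $J=\{0\}$, is given by the coordinate
\[
f(x)=x\prod_{\zeta^{p-1}=1}\Bigl(\frac{[\zeta]_F(x)}{\zeta x}\Bigr)^{1/(p-1)} .
\]

\begin{corollary}
Over any field, exactly two ring automorphisms of $\MGL$ lift to $E_\infty$-maps. They are the identity and the map with $x\mapsto-[-1]_F(x)$.
\end{corollary}

\begin{proof}
These two correspond to $\delta_1$ and $\delta_{-1}$ at every prime. Conversely, an $E_\infty$-automorphism multiplies $B_k$ by a rational number $\lambda_k$. This is an eigenvalue of an automorphism of the lattice $L_k$, so $\lambda_k=\pm1$. Put $\lambda_0=1$. For every odd prime $p$ other than the characteristic, Theorem \ref{main} gives $\lambda_{k+p-1}\equiv\lambda_k\pmod p$ for $k\ge0$, hence $\lambda_{k+p-1}=\lambda_k$. Using $p=3$, or else $p=5$ and $p=7$, we see that the sequence has period $2$.
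\end{proof}

\end{document}
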